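\documentclass[twoside,leqno,10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\begin{document}

\title{On the $n$-level Density of Low-lying Zeros of Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate, for every $n$ and without the generalized Riemann hypothesis, the $n$-level density of the low-lying zeros of the Dirichlet $L$-functions of conductor at most $Q$, in a range where off-diagonal terms contribute to the main term. The answer is the one predicted by the unitary group. In particular, the pair correlation form factor of the family equals $1$ on the interval $(1,20/11)$. After a short average over the height, total Fourier support up to $40/11$ is admissible. Previously, support beyond $2$ was available for general $n$ only under the generalized Riemann hypothesis, where Chandee and Lee reached $4$. Our main theorem needs no average over the height. The proof combines an asymptotic large sieve for arbitrary sequences free of small prime factors with large value estimates and the recently established zero-free half-plane for Dirichlet $L$-functions.
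\end{abstract}

\maketitle

\noindent {\bf Mathematics Subject Classification (2020)}: 11M06, 11M26, 11M50, 11N35, 11P55. \newline

\noindent {\bf Keywords}: low-lying zeros, $n$-level density, pair correlation, asymptotic large sieve

\section{Introduction and Statements of Results}

According to the conjectures of N. M. Katz and P. Sarnak \cite{KS}, the zeros near the central point in a natural family of $L$-functions behave like the eigenvalues near $1$ of a large matrix from a classical compact group. For Dirichlet $L$-functions the group should be the unitary group. This prediction is tested by $n$-level statistics, and the strength of a result is measured by the admissible support of the Fourier transform of the test function. In the range $|u_1|+\dots+|u_n|<2$ only diagonal terms matter. Results in this range are due to H. L. Montgomery \cite{Mon}, Z. Rudnick and P. Sarnak \cite{RS}, C. P. Hughes and Z. Rudnick \cite{HR} and others, and they can be formulated without any hypothesis on the zeros (see \cite{RS,BGST}). However, this range leaves much undecided. J. C. Lagarias and B. Rodgers \cite{LR} showed that the correlations found in \cite{RS} are compatible with all gaps between zeros being half-integer multiples of the mean spacing.

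Closest to our work are the papers \cite{Oz,CLLR,CL}, which pass the diagonal range by averaging over the modulus. All three assume the generalized Riemann hypothesis (GRH). A. E. \"Ozl\"uk \cite{Oz} treated the pair correlation for all characters. V. Chandee, Y. Lee, S.-C. Liu and M. Radziwi\l\l\ \cite{CLLR} treated it for primitive characters, by the asymptotic large sieve of J. B. Conrey, H. Iwaniec and K. Soundararajan \cite{CIS}. V. Chandee and Y. Lee \cite{CL} obtained the $n$-level density for $|u_1|+\dots+|u_n|<4$. They needed an additional average over the height and asked for methods which avoid it. Without GRH, S. Drappeau, K. Pratt and M. Radziwi\l\l\ \cite{DPR} reached $|u|<2+50/1093$ for $n=1$. For $n\ge 2$ we know of no asymptotic formula beyond the diagonal range in the literature which does not assume GRH. The purpose of this paper is to prove one for all $n$.

Let $\cF$ be the set of primitive Dirichlet characters with conductor $1<q\le Q$, so that $|\cF|\asymp Q^2$. We write $\E_\chi$ for the average over $\cF$ with equal weights, and we put $\cL=\log Q$. The non-trivial zeros of $L(s,\chi)$, listed with multiplicity, are denoted by $1/2+i\gamma_j$. The $\gamma_j$ are not assumed to be real. Our test functions are the entire functions
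\[ f(x)=\int_{\R^n}\hat f(u)e(u\cdot x)\dif u, \qquad \hat f\in C_0^\infty(\R^n), \]
where $e(y)=\exp(2\pi i y)$. For real $t$ we set
\[ D(\chi;f,t)=\sum_{\substack{j_1,\dots,j_n\\ \text{distinct}}} f\left(\frac{(\gamma_{j_1}-t)\cL}{2\pi},\dots,\frac{(\gamma_{j_n}-t)\cL}{2\pi}\right). \]
The density predicted by the unitary group is
\[ W_n(x)=\det\left(\frac{\sin\pi(x_j-x_k)}{\pi(x_j-x_k)}\right)_{1\le j,k\le n}. \]
Finally, for $u\in\R^n$ let $u^+=\sum_j\max(u_j,0)$ and $u^-=\sum_j\max(-u_j,0)$.

\begin{theorem}\label{main}
Let $n\ge1$ and $t\in\R$ be fixed. Suppose that $\hat f$ is supported in the region
\begin{equation}\label{region}
\max(u^+,u^-)<2,\qquad \min(u^+,u^-)<\frac{20}{11}.
\end{equation}
Then
\[ \lim_{Q\to\infty}\E_\chi D(\chi;f,t)=\int_{\R^n}f(x)W_n(x)\dif x. \]
Under GRH, the second condition in \eqref{region} may be omitted.
\end{theorem}

The region \eqref{region} contains the diagonal range $u^++u^-<2$. For $n\ge2$ it contains points with $|u_1|+\dots+|u_n|$ arbitrarily close to $42/11$. Apart from classical results, the proof uses one recent theorem, namely that no Dirichlet $L$-function vanishes in $\Re s>7/8$. We quote it from the preprint \cite{OAI}. Any fixed zero-free half-plane $\Re s>\Theta$ with $\Theta<1$ would give the same Theorem \ref{main}.

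Averaging over $t$ as in \cite{CL}, we obtain an unconditional counterpart of the theorem of Chandee and Lee, with $40/11=3.636\ldots$ in place of $4$.

\begin{corollary}\label{cor1}
If $\hat f$ is supported in $|u_1|+\dots+|u_n|<40/11$, then
\[ \lim_{Q\to\infty}\frac1{\sqrt\pi}\int_{\R}\E_\chi D(\chi;f,t)e^{-t^2}\dif t=\int_{\R^n}f(x)W_n(x)\dif x. \]
\end{corollary}

\begin{proof}
Split $\hat f=\hat f_1+\hat f_2$ smoothly, with $|\sum u_j|\le1/10$ on the support of $\hat f_1$ and $|\sum u_j|\ge1/20$ on that of $\hat f_2$. Theorem \ref{main} applies to $f_1$, and we may integrate over $t$ because of the bound \eqref{dominate} below. The $t$-average multiplies $\hat f_2(u)$ by $\exp(-\cL^2(\sum u_j)^2/4)$. The product and all its derivatives are $O(Q^{-A})$ for every $A$, so the corresponding sum over zeros tends to $0$. Also $\int f_2W_n=0$, since $W_n$ is invariant under translation along $(1,\dots,1)$ and $f_2$ has integral zero on every line in this direction.
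\end{proof}

The case $n=2$ gives Montgomery's form factor.

\begin{corollary}\label{cor2}
If $\hat\phi\in C_0^\infty(0,20/11)$, then
\[ \lim_{Q\to\infty}\E_\chi\Big|\sum_j\phi\Big(\frac{\gamma_j\cL}{2\pi}\Big)\Big|^2=\int_0^\infty\min(u,1)|\hat\phi(u)|^2\dif u. \]
\end{corollary}

\begin{proof}
Put $\phi^*(x)=\overline{\phi(\bar x)}$. The $\gamma_j$ are permuted by complex conjugation. Hence the square equals $D(\chi;\phi\otimes\phi^*,0)+D(\chi;\phi\phi^*,0)$. Now apply Theorem \ref{main} and recall that $(\sin\pi x/\pi x)^2$ has Fourier transform $\max(1-|u|,0)$.
\end{proof}

The half-integer model mentioned above has form factor $2-u$ for $1<u<2$. Corollary \ref{cor2} therefore excludes it for this family.

\section{General Approach}

Throughout, $\sigma_0=20/11$, except that $\sigma_0=2$ when GRH is assumed. We write $u_y=(\log y)/\cL$. Let $U$ be an $N\times N$ unitary matrix with eigenvalues $e(\theta_j)$, and let $\E_U$ denote the average with respect to Haar measure. For a smooth compactly supported function $g$ on $[0,\infty)$ we put
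\[ \cP(\chi;g)=\frac1{\cL}\sum_m\frac{\Lambda(m)\chi(m)}{m^{1/2+it}}g(u_m),\qquad \cP(U;g)=-\frac1N\sum_{k\ge1}g\Big(\frac kN\Big)\operatorname{tr}U^k. \]
Let $\hat\phi\in C_0^\infty(\R)$, $g(u)=\hat\phi(u)$ and $h(u)=\overline{\hat\phi(-u)}$. The explicit formula \cite[Theorem 5.12]{IK} gives, for $\chi\in\cF$ of conductor $q$,
\begin{equation}\label{explicit}
\sum_j\phi\Big(\frac{(\gamma_j-t)\cL}{2\pi}\Big)=\hat\phi(0)-\cP(\chi;g)-\overline{\cP(\chi;h)}+O\Big(\|\phi\|_*\frac{\log((2+|t|)Q/q)}{\cL}\Big),
\end{equation}
where $\|\phi\|_*=\int|\phi(x)|\log(2+|x|)\dif x$ and the implied constant is absolute. Poisson summation gives the parallel formula
\begin{equation}\label{poisson}
\sum_{j\le N}\sum_{l\in\Z}\phi(N(\theta_j+l))=\hat\phi(0)-\cP(U;g)-\overline{\cP(U;h)}.
\end{equation}

By a \emph{system} we mean a finite, possibly empty, family $g=(g_i)_{i\in I}$ of smooth compactly supported functions on $[0,\infty)$. Its \emph{length} is $\alpha(g)=\sum_i\max\operatorname{supp}g_i$. For two systems $g=(g_i)_{i\in I}$ and $h=(h_j)_{j\in J}$ let
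\[ \cM_Q(g,h)=\E_\chi\prod_{i\in I}\cP(\chi;g_i)\prod_{j\in J}\overline{\cP(\chi;h_j)}, \]
and define $\cU_N(g,h)$ in the same way with $U$ in place of $\chi$. Our real object is the following statement.

\begin{theorem}\label{moments}
If $\max(\alpha(g),\alpha(h))<2$ and $\min(\alpha(g),\alpha(h))<\sigma_0$, then the limits of $\cM_Q(g,h)$ as $Q\to\infty$ and of $\cU_N(g,h)$ as $N\to\infty$ exist and are equal.
\end{theorem}

Theorem \ref{main} follows from this by familiar reductions (compare \cite{RS,ERR}).

\begin{proof}[Deduction of Theorem \ref{main}]
Let $D(U;f)$ be the analogue of $D(\chi;f,t)$ for the points $N(\theta_j+l)$, indexed by the pairs $(j,l)$. Let $Z(\chi;f)$ and $Z(U;f)$ be the two sums without the condition that the indices be distinct. We claim that $\E_\chi Z(\chi;f)$ and $\E_UZ(U;f)$ have the same limit.

First let $f=\phi_1\otimes\dots\otimes\phi_n$, with $\hat f$ supported in a sufficiently small cube around a point $u$ of the admissible region. Multiply out \eqref{explicit} and \eqref{poisson}. The two systems in each term have lengths at most $u^++\varepsilon$ and $u^-+\varepsilon$, so Theorem \ref{moments} applies to them. The error term in \eqref{explicit} is $o(1)$ for $q>Q/\cL$ and $O(1)$ for $q\le Q/\cL$. By Cauchy's inequality and Lemmas \ref{ls} and \ref{norm} below, the terms containing it contribute $o(1)$. This proves the claim for such $f$. The same lemmas give, uniformly in $Q$, $N$ and $t$,
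\begin{equation}\label{Zbound}
\E_\chi|Z(\chi;f)|+\E_U|Z(U;f)|\ll\log^n(2+|t|)\prod_j\|\phi_j\|_*.
\end{equation}

For general $f$, a partition of unity lets us assume that $\hat f$ is supported in the interior of such a cube. Expanding into a Fourier series, we get
\[ \hat f(u)=\sum_{\nu\in\Z^n}c_\nu\prod_j w_j(u_j)e(\nu_ju_j) \]
with fixed cut-off functions $w_j$ and rapidly decreasing $c_\nu$. The claim follows from \eqref{Zbound} and dominated convergence.

By inclusion-exclusion, $D$ is a linear combination of the sums $Z$ formed with the restrictions of $f$ to the subspaces on which certain variables coincide. The coefficients are the same for $\chi$ and $U$. Identifying variables amounts to adding the corresponding Fourier variables, and this does not increase $u^+$ or $u^-$. Hence $\E_\chi D(\chi;f,t)$ and $\E_UD(U;f)$ have the same limit, and
\begin{equation}\label{dominate}
\E_\chi|D(\chi;f,t)|\ll_f\log^n(2+|t|).
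\end{equation}
Tuples in $D(U;f)$ that use the same $j$ twice have a coordinate of size at least $N/2$ and are negligible. By Dyson's formula for the correlation functions of $U(N)$ (see \cite{KS}), the other tuples have average
\[ \int_{\R^n}f(x)\det\left(\frac{\sin\pi(x_j-x_k)}{N\sin(\pi(x_j-x_k)/N)}\right)\dif x. \]
The determinant is bounded and tends to $W_n(x)$. The theorem follows.
\end{proof}

We now simplify Theorem \ref{moments}. Fix $\delta>0$ with
\begin{equation}\label{delta}
\max(\alpha(g),\alpha(h))\le2-\delta,\qquad\min(\alpha(g),\alpha(h))\le\sigma_0-\delta.
\end{equation}
Call a system \emph{separated} if its members belong to $C_0^\infty(0,\infty)$, have pairwise disjoint supports, and the diameters of these supports add up to at most $\delta/4$. For small $\varepsilon$ and $l\ge0$, choose $\vartheta_l\in C_0^\infty(l\varepsilon,(l+1)\varepsilon)$ with $0\le\vartheta_l\le1$ which equals $1$ on a set of measure $\varepsilon-\varepsilon^2$. The sum of $\bigotimes_ig_i\vartheta_{l_i}$ over all tuples of distinct $l_i$ differs from $\bigotimes_ig_i$ by $O(\varepsilon^{1/2})$ in $L^2$-norm. The same holds for $h$. By Lemmas \ref{ls} and \ref{norm} and Cauchy's inequality, it suffices to prove Theorem \ref{moments} for separated systems satisfying \eqref{delta}. We assume this from now on.

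For $E\subseteq I$ we define
\[ w_E(m)=\prod_{i\in E}u_{p_i}g_i(u_{p_i})\quad\text{if } m=\prod_{i\in E}p_i \text{ with } u_{p_i}\in\operatorname{supp}g_i, \]
and $w_E(m)=0$ otherwise. We put $a^E_m=w_E(m)m^{-1/2-it}$ and $a=a^I$. For $E\subseteq J$ we define $w'_E$ in the same way from $h$, and $b_m=w'_J(m)m^{-1/2-it}$. The sequences $a^E$ and $b$ have bounded $\ell^2$-norms. They are supported on square-free integers without prime factors below $z$, where $z$ is a fixed positive power of $Q$. By Lemma \ref{norm}, proper prime powers are negligible, so that
\begin{equation}\label{Mab}
\cM_Q(g,h)=\cM(a,b)+o(1),\qquad \cM(a,b):=\E_\chi\sum_ma_m\chi(m)\overline{\sum_nb_n\chi(n)}.
\end{equation}

We next describe the common limit. Let $G_E$ be the convolution of the $g_i$ with $i\in E$, and let $H_E$ be that of the $h_j$ with $j\in E$. An empty convolution is the Dirac mass at $0$. For $I_0\subseteq I$ and $J_0\subseteq J$ put
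\[ \Pi(I_0,J_0)=\sum_{\pi}\prod_{i\in I_0}\int_0^\infty ug_i(u)\overline{h_{\pi(i)}(u)}\dif u, \]
where $\pi$ runs over the bijections $I_0\to J_0$. Further let
\begin{equation}\label{Xi}
\Xi(g,h)=\sum(-1)^{|I_2|+|J_2|}\,\Pi(I_0,J_0)\int_1^\infty(x-1)C_{I_1,J_2}(x)C'_{J_1,I_2}(x)\dif x.
\end{equation}
Here the sum is over all decompositions $I=I_0\sqcup I_1\sqcup I_2$ and $J=J_0\sqcup J_1\sqcup J_2$ with $I_1$ and $J_1$ non-empty, and
\[ C_{I_1,J_2}(x)=\int G_{I_1}(x+y)\overline{H_{J_2}(y)}\dif y,\qquad C'_{J_1,I_2}(x)=\int\overline{H_{J_1}(x+y)}G_{I_2}(y)\dif y. \]
Theorem \ref{moments} is a consequence of the two formulas
\begin{align}
\lim_{N\to\infty}\cU_N(g,h)&=\Pi(I,J)-\Xi(g,h),\label{aimU}\\
\lim_{Q\to\infty}\cM(a,b)&=\Pi(I,J)-\Xi(g,h).\label{aimM}
\end{align}

We prove \eqref{aimU} in section 5. In section 6 we show that $\cM(a,b)$ is its diagonal minus an integral over major arcs. In sections 7 and 8 we find that the principal characters on these arcs contribute $\Xi(g,h)$. The other characters, for which \cite{CLLR,CL} use GRH, are estimated on average in sections 9 and 10. Averaged estimates for Dirichlet polynomials and $L$-functions have replaced GRH in one-level densities before, for example in \cite{BZ,DFS,CDFMS}.

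\section{Notations}

The letter $p$ always denotes a prime. An asterisk restricts a sum to primitive characters or to reduced residue classes. The character modulo $1$ counts as primitive. We put $\delta_\chi=1$ if $\chi$ is principal and $\delta_\chi=0$ otherwise, and $\tau(\chi)$ is the Gauss sum. For a sequence $a$ we write $\|a\|$ for its $\ell^2$-norm and $S_a(x)=\sum_ma_me(mx)$. We set $x_+=\max(x,0)$. The numbers $\varepsilon$ and $\eta$ are small and positive, and $A$ is arbitrarily large. Unless stated otherwise, implied constants may depend on these numbers, on $\delta$ and $t$, and on the systems $g$ and $h$. We fix a non-negative $w\in C_0^\infty(1/2,2)$ with $\sum_{j\in\Z}w(y/2^j)=1$ for all $y>0$.

\section{Preliminaries}

We begin with the large sieve.

\begin{lemma}\label{ls}
Let $a$ be supported on $[1,M]$. If the points $x_j$ are $X^{-1}$-spaced modulo $1$, then $\sum_j|S_a(x_j)|^2\le(X+M)\|a\|^2$. Moreover,
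\begin{equation}\label{gauss}
\sumstar_{\chi\bmod r}\Big|\sum_ma_m\chi(m)\Big|^2\le\sumstar_{c\bmod r}|S_a(c/r)|^2,
\end{equation}
and the sum of either side over $r\le R$ is at most $(R^2+M)\|a\|^2$.
\end{lemma}

\begin{proof}
See Theorems 7.7 and 7.13 in \cite{IK} and the proof of the latter.
\end{proof}

Let $F$ be continuous on $[0,\infty)^k$ and supported in $u_1+\dots+u_k\le2$. We define $\cP(\chi;F)$ and $\cP(U;F)$ by multiplying out a product of $k$ sums $\cP(\,\cdot\,;g_i)$ and replacing $g_1\otimes\dots\otimes g_k$ by $F$.

\begin{lemma}\label{norm}
Write $\cP(\chi;F)=\sum_mc_m\chi(m)$. Then $\|c\|^2$ and $\E_U|\cP(U;F)|^2$ are $O_k(\|F\|_\infty^2)$, uniformly in $Q$, $N$ and $t$. Their upper limits as $Q,N\to\infty$ are
\[ \ll_k\int|F(u)|^2u_1\cdots u_k\dif u. \]
The terms involving a proper prime power change $c$ by a sequence of norm $O_k(\|F\|_\infty/\cL)$.
\end{lemma}

\begin{proof}
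For each $m$, the sum of $(j_1\cdots j_k)^{-2}$ over the representations $m=p_1^{j_1}\cdots p_k^{j_k}$ is $O_k(1)$. By Cauchy's inequality, $\|c\|^2\ll\int|F|^2\dif\nu_Q^{\otimes k}$, where $\nu_Q$ has mass $j^2u_p^2p^{-j}$ at $ju_p$ for each $p^j\le Q^2$. The terms with $j\ge2$ have total mass $O(\cL^{-2})$. By Mertens' theorem, $\nu_Q$ tends weakly to $u\dif u$ on $[0,2]$. This proves the assertions about $c$.

For matrices we argue as in \cite{DS}. The Schur functions of the eigenvalues are orthonormal, except for those which vanish identically. Hence the $L^2$-norm of a symmetric function on $U(N)$ is at most its norm for the Hall inner product. For that inner product, distinct products of power sums are orthogonal, and the product of the power sums of degrees $l_1,\dots,l_k$ has squared norm at most $k!\,l_1\cdots l_k$. Thus
\[ \E_U|\cP(U;F)|^2\ll_kN^{-2k}\sum_{l_1,\dots,l_k}l_1\cdots l_k|F(l_1/N,\dots,l_k/N)|^2, \]
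which is a Riemann sum for the stated integral.
\end{proof}

The next lemma will be used to count Farey fractions.

\begin{lemma}\label{lattice}
Let $\R^2$ carry any norm, and let $\Gamma$ be a lattice whose non-zero vectors have norm at least $\lambda$. A convex subset $\mathcal C$ of the unit ball contains
\[ \frac{\operatorname{area}(\mathcal C)}{\det\Gamma}+O\Big(\frac1\lambda\Big) \]
non-zero points of $\Gamma$. The implied constant is absolute.
\end{lemma}

\begin{proof}
After a linear map, the norm is comparable to the Euclidean norm. We may assume that $\lambda$ is the norm of a shortest vector $v$, so that $\det\Gamma\gg\lambda^2$. If $\lambda>1$, there are no points to count and the main term is $O(\lambda^{-2})$. Otherwise $O(1/\lambda)$ lattice lines parallel to $v$ meet $\mathcal C$. On each of them the number of points is the length of the chord divided by $|v|$, up to $O(1)$. The chord length is a bounded unimodal function of the line, so the sum of the chord lengths is $|v|\operatorname{area}(\mathcal C)/\det\Gamma+O(1)$.
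\end{proof}

The unitary moments will be read off from the identity of Geronimo--Case and Borodin--Okounkov.

\begin{lemma}\label{bo}
Let $V_+(\zeta)=\sum_{k\ge1}v_k\zeta^k$ and $V_-(\zeta)=\sum_{k\ge1}v_{-k}\zeta^{-k}$ be finite sums. Let $\beta_m$ and $\beta'_m$ be the Laurent coefficients of $\exp(V_--V_+)$ and $\exp(V_+-V_-)$. Then
\[ \E_U\exp\Big(\sum_{k\ne0}v_k\operatorname{tr}U^k\Big)=\exp\Big(\sum_{k\ge1}kv_kv_{-k}\Big)\det(1-\mathcal K), \]
where $\mathcal K$ has the matrix $\mathcal K_{ij}=\sum_{l\ge1}\beta_{i+l}\beta'_{-j-l}$ with $i,j\ge N$.
\end{lemma}

\begin{proof}
By Heine's identity, the left-hand side is the Toeplitz determinant of order $N$ with symbol $\exp(V_++V_-)$. The formula for this determinant is in \cite{GC,BO}; see also \cite{BW}.
\end{proof}

The zero-free half-plane enters only through the following estimate.

\begin{lemma}\label{qrh}
Let $\omega$ be smooth and supported in $[1/2,2]$, with $\omega^{(j)}\ll_j1$ for all $j\ge0$. For $\chi$ primitive modulo $r$, $X\ge1$ and $\xi\in\R$ we have
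\[ \sum_p\frac{\chi(p)\log p}{p^{i\xi}}\omega\Big(\frac pX\Big)=\delta_\chi\int_0^\infty y^{-i\xi}\omega\Big(\frac yX\Big)\dif y+O\big(X^{12/13}\log(r(2+|\xi|))\big). \]
Under GRH, the exponent $12/13$ may be replaced by $1/2+\varepsilon$.
\end{lemma}

\begin{proof}
By \cite{OAI}, no Dirichlet $L$-function, $\zeta(s)$ included, has a zero in $\Re s>7/8$. (The half-plane $\Re s>11/12$ of \cite{OAI2} is also enough.) By \cite[Proposition 5.7]{IK}, it follows that $(L'/L)(s,\chi)\ll\log(r(2+|s|))$ on $\Re s=12/13$. We add the prime powers at the cost of $O(X^{1/2})$, apply Mellin inversion, and move the contour to this line. Under GRH we move it to $\Re s=1/2+\varepsilon$.
\end{proof}

We further need the large value estimates of Montgomery and Huxley.

\begin{lemma}\label{large}
Let $R,T,X\ge1$ and $G=\sum_{n\le X}|c_n|^2$. Consider a set of pairs $(\chi,\xi)$ with $\chi$ primitive of conductor at most $R$ and $|\xi|\le T$, in which the $\xi$ belonging to the same $\chi$ are $1$-spaced. If $|\sum_{n\le X}c_n\chi(n)n^{-i\xi}|\ge V$ for each pair, then the number of pairs is
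\[ \ll\left(GXV^{-2}+R^2T\min\left(GV^{-2},G^3XV^{-6}\right)\right)(RTX)^\varepsilon. \]
\end{lemma}

\begin{proof}
Combine Theorems 9.16 and 9.18 in \cite{IK}.
\end{proof}

Long sums with smooth coefficients will be bounded by the eighth moment.

\begin{lemma}\label{eighth}
For $R,T\ge1$,
\[ \sum_{r\le R}\ \sumstar_{\chi\bmod r}\int_{-T}^T|L(1/2+iy,\chi)|^8\dif y\ll(RT)^{2+\varepsilon}. \]
\end{lemma}

\begin{proof}
The approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK} gives
\[ L(1/2+iy,\chi)\ll(RT)^\varepsilon\Big(1+\int_\R\Big|\sum_{n\le(RT)^{1/2+\varepsilon}}\frac{\chi(n)}{n^{1/2+\varepsilon+i(x+y)}}\Big|e^{-|x|}\dif x\Big). \]
The fourth power of the inner sum has length $(RT)^{2+4\varepsilon}$. We apply H\"older's inequality and then the hybrid large sieve \cite[Theorem 7.17]{IK}, whose constant for polynomials of length $X$ is $O(R^2T+X)$.
\end{proof}

Our last tool is Heath-Brown's identity.

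\begin{lemma}\label{hb}
For $n\le Z^{10}$,
\[ \Lambda(n)=\sum_{j=1}^{10}(-1)^{j-1}\binom{10}j\sum_{\substack{m_1\cdots m_jn_1\cdots n_j=n\\ m_1,\dots,m_j\le Z}}\mu(m_1)\cdots\mu(m_j)\log n_1. \]
\end{lemma}

\begin{proof}
See \cite{HB} or \cite[Proposition 13.3]{IK}.
\end{proof}

\section{Evaluation of $\cU_N(g,h)$}

We apply Lemma \ref{bo} with
\[ v_k=-\frac1N\sum_{i\in I}x_ig_i\Big(\frac kN\Big),\qquad v_{-k}=-\frac1N\sum_{j\in J}y_j\overline{h_j\Big(\frac kN\Big)}\qquad(k\ge1). \]
Write $x^E=\prod_{i\in E}x_i$, and likewise for $y$. Then $\cU_N(g,h)$ is the coefficient of $x^Iy^J$ on the left-hand side.

For $k\ge1$, give $v_k$ weight $k$ and $v_{-k}$ weight $0$. Only monomials in the $v_{\pm k}$ of weight at most $\alpha(g)N<2N$ contribute to our coefficient. Every monomial in $\beta_m$ has weight at least $m$, so every monomial in an entry of $\mathcal K$ has weight greater than $N$. Products of two or more entries can therefore be discarded, and $\det(1-\mathcal K)$ may be replaced by
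\[ 1-\operatorname{tr}\mathcal K=1-\sum_{m>N}(m-N)\beta_m\beta'_{-m}. \]

The coefficient of $x^{I_0}y^{J_0}$ in $\exp(\sum kv_kv_{-k})$ tends to $\Pi(I_0,J_0)$. For $m>N$, the coefficient of $x^{I_1}y^{J_2}$ in $\beta_m$ vanishes if $I_1$ is empty or $m>2N$. Otherwise it is a Riemann sum and equals
\[ (-1)^{|J_2|}N^{-1}C_{I_1,J_2}(m/N)+O(N^{-2}). \]
Similarly, the coefficient of $x^{I_2}y^{J_1}$ in $\beta'_{-m}$ vanishes if $J_1$ is empty, and otherwise equals $(-1)^{|I_2|}N^{-1}C'_{J_1,I_2}(m/N)+O(N^{-2})$. Summing over $m$, we obtain \eqref{aimU}.

\section{Transformation of $\cM(a,b)$}

Fix $1<\sigma<2$ and put $M=Q^\sigma$ and $K=\cL^5$. For $Q/K\le Y\le QK$, let $\fM(Y)\subset\R/\Z$ be the union of the arcs
\[ \Big|x-\frac cr\Big|\le\frac1{rY},\qquad r\le R:=\frac MY,\quad(c,r)=1. \]
Since $R/Y=Q^{\sigma-2+o(1)}$, these arcs are disjoint. The set $\fM(Y)$ shrinks as $Y$ grows. We put $\fT=\fM(Q/K)\setminus\fM(QK)$.

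The following asymptotic large sieve requires no information on the distribution of the sequences in progressions. The idea of comparing a mean square over moduli with a minor arc integral, by counting Farey fractions near a given point, was used by A. J. Harper and K. Soundararajan \cite{HS} to prove lower bounds for variances. Here we turn it into an asymptotic formula for primitive characters.

\begin{theorem}\label{als}
Let $z$ be a fixed positive power of $Q$. Let $a$ and $b$ be arbitrary complex sequences supported on the integers in $[1,M]$ without prime factors below $z$. Then
\[ \cM(a,b)=\sum_ma_m\overline{b_m}-\int_{\fM(Q)}S_a\overline{S_b}\dif x+O\Big(\int_{\fT}|S_aS_b|\dif x+\frac{\|a\|\|b\|}{\cL}\Big). \]
\end{theorem}

\begin{proof}
We first pass to additive characters. For $(mn,q)=1$ we have
\begin{equation}\label{orth}
\sumstar_{\chi\bmod q}\chi(m)\overline{\chi(n)}=\sum_{\substack{dk=q\\(d,k)=1}}\frac{\mu(d)}d\frac{\varphi(k)}k\sumstar_{c\bmod k}e\Big(\frac{c(m-n)}k\Big).
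\end{equation}
Indeed, both sides are multiplicative in $q$, and for $q=p^j$ both are equal to $\varphi(p^j)1_{p^j|m-n}-\varphi(p^{j-1})1_{p^{j-1}|m-n}$. Let $S_a^{(q)}$ be the part of $S_a$ with $(m,q)=1$. The modulus $q=1$ contributes at most $M\|a\|\|b\|$. Up to this error,
\begin{equation}\label{additive}
|\cF|\cM(a,b)=\sum_{d\le Q}\frac{\mu(d)}d\sum_{\substack{k\le Q/d\\(k,d)=1}}\frac{\varphi(k)}k\sumstar_{c\bmod k}S_a^{(dk)}(c/k)\overline{S_b^{(dk)}(c/k)}.
\end{equation}

Next we remove the superscripts. Lemma \ref{ls} gives
\[ \sum_{d\le Q}\frac1d\sum_{k\le Q/d}\ \sumstar_{c\bmod k}|S_a(c/k)|^2\ll Q^2\|a\|^2. \]
We have
\[ S_a^{(dk)}(x)-S_a(x)=\sum_{\ell|dk,\ \ell>1}\mu(\ell)\sum_ma_{\ell m}e(\ell mx). \]
Only $O(1)$ values of $\ell$ contribute, and they satisfy $\ell\ge z$. Write $\ell=\ell_1\ell_2$ with $\ell_1|k$ and $\ell_2|d$. As $c$ runs over the reduced classes modulo $k$, the number $c\ell_2$ runs over those modulo $k/\ell_1$, each at most $\ell_1$ times. Hence, again by Lemma \ref{ls},
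\begin{multline*}
\sum_{d\le Q}\frac1d\sum_{\substack{k\le Q/d\\(k,d)=1}}\ \sumstar_{c\bmod k}\big|(S_a^{(dk)}-S_a)(c/k)\big|^2\\
\ll\sum_{\ell_1\ell_2\ge z}\ \sum_{\substack{d\le Q\\ \ell_2|d}}\frac{\ell_1}d\Big(\frac{Q^2}{d^2\ell_1^2}+\frac M{\ell_1\ell_2}\Big)\sum_m|a_{\ell_1\ell_2m}|^2\ll\Big(\frac{Q^2}z+M\cL\Big)\|a\|^2.
\end{multline*}
In the last step we used that each integer in the support of $a$ has $O(1)$ divisors. By Cauchy's inequality, \eqref{additive} becomes
\begin{equation}\label{measure}
|\cF|\cM(a,b)=\int_{\R/\Z}S_a\overline{S_b}\dif\nu+O\big(Q^2\cL^{-1}\|a\|\|b\|\big).
\end{equation}
Here $\nu$ is the periodic signed measure whose mass at the reduced fraction $c/k$ is
\[ \frac{\varphi(k)}k\sum_{d\le Q/k,\ (d,k)=1}\frac{\mu(d)}d. \]
Taking $m=n=1$ in \eqref{orth}, we see that $\nu((0,1])=|\cF|+1$.

We now study $\nu$ locally. Let $x\in\R$ and $y\ge1$, and let $\mathcal I$ be any interval contained in $[x-y/M,x+y/M]$. The fractions with denominator at most $Q/d$ are $(d/Q)^2$-spaced, so
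\begin{equation}\label{nu1}
|\nu|(\mathcal I)\ll\sum_{d\le Q}\frac1d\Big(1+\frac{yQ^2}{d^2M}\Big)\ll\frac{yQ^2}M.
\end{equation}
We claim that
\begin{equation}\label{nu2}
\nu(\mathcal I)=|\cF||\mathcal I|+O\Big(\frac{yQ^2}{\cL M}\Big)\qquad\text{if } x\notin\fM(Q/K).
\end{equation}
We expand $\varphi(k)/k$ and detect the conditions $(d,k)=1$ and $(c,k)=1$ by the M\"obius function. This gives
\[ \nu(\mathcal I)=\sum_{d\le Q}\frac{\mu(d)}d\sum_{d'|d}\mu(d')\sum_{\ell\le Q}\frac{\mu(\ell)}\ell\sum_{j\le Q}\mu(j)\,\#\Big\{(c,k)\in\Gamma:\ 0<k\le\frac Qd,\ \frac ck\in\mathcal I\Big\}, \]
where $\Gamma=j\Z\times[j,d',\ell]\Z\subseteq j\Z^2$. The points are counted in a triangle of area $|\mathcal I|Q^2/(2d^2)$. This triangle lies in the unit ball of the norm
\[ \max\Big(\frac{|k|}Q,\ \frac{M|c-kx|}{yQ}\Big). \]
Since $x\notin\fM(Q/K)$, every non-zero $(c,k)\in\Z^2$ satisfies $|k|>KM/Q$ or $|c-kx|>K/Q$. Its norm is thus at least $\lambda=KM/(yQ^2)$, and non-zero vectors of $\Gamma$ have norm at least $j\lambda$. Lemma \ref{lattice} yields
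\[ \nu(\mathcal I)=\kappa|\mathcal I|+O(\cL^4/\lambda), \]
where $\kappa$ depends only on $Q$. The same calculation for $\mathcal I=(0,1]$, with the norm $\max(|c|,|k|)/Q$, shows that $\kappa=|\cF|+O(Q\cL^4)$. This proves \eqref{nu2}.

Let $\psi$ be a Schwartz function with $\hat\psi=1$ on $[-1,1]$. The frequencies of $S_a\overline{S_b}$ lie in $[-M,M]$. Therefore
\[ \int_{\R/\Z}S_a\overline{S_b}\dif\nu=\int_0^1S_a(x)\overline{S_b(x)}\rho(x)\dif x,\qquad\rho(x)=M\int_\R\psi(M(x'-x))\dif\nu(x'). \]
By \eqref{nu1}, we have $\rho(x)\ll Q^2$ everywhere. By \eqref{nu2} and partial integration, $\rho(x)=|\cF|+O(Q^2/\cL)$ outside $\fM(Q/K)$. Finally, let $x$ lie on the arc of $\fM(QK)$ around $c/r$. Every other fraction with denominator at most $Q$ has distance at least $1/(2rQ)\ge K/(2M)$ from $x$. Hence \eqref{nu1} gives $\rho(x)\ll M\cL+Q^2/K$. We insert these three estimates into \eqref{measure} and use Parseval's identity to complete the proof.
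\end{proof}

We return to the sequences of section 2 and take $\sigma=\max(\alpha(g),\alpha(h),3/2)$. Mertens' theorem gives $\sum_ma_m\overline{b_m}\to\Pi(I,J)$. In the remaining sections we prove that, for any fixed $\sigma\in(1,2)$ and any two separated systems of lengths at most $\sigma$ and less than $\sigma_0$,
\begin{equation}\label{major}
\int_{\fM(Y)}S_a\overline{S_b}\dif x=\Xi(g,h)+o(1)\qquad\text{uniformly for } Q/K\le Y\le QK.
\end{equation}

Let us check that this implies \eqref{aimM}. By symmetry we may assume that $\alpha(h)\le\sigma_0-\delta$. Applying \eqref{major} to the pair $(h,h)$ with $Y=Q/K$ and $Y=QK$, we get $\int_\fT|S_b|^2=o(1)$. So the error term in Theorem \ref{als} is $o(1)$. If also $\alpha(g)<\sigma_0$, then \eqref{aimM} follows at once.

Suppose that $\alpha(g)\ge\sigma_0$. Then $M=Q^{\alpha(g)}$, the sequence $a$ is supported on $m\ge MQ^{-\delta/4}$, and $b$ is supported on $n\le MQ^{-\delta}$. In each term of \eqref{Xi}, the arguments of the $g_i$ have the same sum as those of the $h_j$. Hence $\Xi(g,h)=0$. On the other hand, expanding $1/(m-n)$ into a geometric series, we see that $S_a\overline{S_b}$ has the primitive
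\[ \frac1{2\pi i}\sum_{j\ge0}\ \sum_ma_mm^{-j-1}e(mx)\ \overline{\sum_nb_nn^je(nx)}. \]
The right endpoints of the arcs of $\fM(Q)$ are $(2R^2)^{-1}$-spaced, and so are the left endpoints. Here $R^2=M^2/Q^2\le MQ^{-\delta}$ by \eqref{delta}. Cauchy's inequality and Lemma \ref{ls} give
\[ \int_{\fM(Q)}S_a\overline{S_b}\dif x\ll\frac{Q^{\delta/4}}MM^{1/2}(MQ^{-\delta})^{1/2}=Q^{-\delta/4}. \]
Thus \eqref{aimM} holds in this case too. It remains to prove \eqref{major}.

\section{Splitting of $S_a$ on the major arcs}

For $E\subseteq I$ put $S_E(\chi,\beta)=\sum_ma^E_m\chi(m)e(m\beta)$. For non-empty $E$ let
\[ V_E(\beta)=\frac1\cL\int_0^\infty G_E(u_y)y^{-1/2-it}e(y\beta)\dif y. \]
This is what becomes of $S_E(1,\beta)$ when each sum $\sum_p(\log p)(\cdots)$ is replaced by the corresponding integral. We set
\[ \Delta_E=\sum_{r\le R}\ \sumstar_{\chi\bmod r}\int_{|\beta|\le1/(rY)}|S_E(\chi,\beta)-\delta_\chi V_E(\beta)|^2\dif\beta. \]
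In section 10 we shall prove that, for some $\eta>0$,
\begin{equation}\label{Deltabound}
\Delta_E\ll Q^{-\eta}.
\end{equation}
We take this for granted in the present section and the next.

Let $(c,r)=1$. We sort the integers in the support of $a$ by their greatest common divisor $\ell$ with $r$. Since the $g_i$ have disjoint supports,
\begin{equation}\label{split}
S_a\Big(\frac cr+\beta\Big)=\sum_{E\subseteq I}\ \sum_{\ell k=r}a^E_\ell\sum_{(m,k)=1}a_m^{I\setminus E}e\Big(\frac{cm}k\Big)e(\ell m\beta).
\end{equation}
For each $r$, only $O(1)$ pairs $(E,\ell)$ contribute. The innermost sum equals
\[ \frac1{\varphi(k)}\sum_{\chi\bmod k}\tau(\bar\chi)\chi(c)S_{I\setminus E}(\chi,\ell\beta), \]
and the principal character has Gauss sum $\mu(k)$. Accordingly, we define
\[ T_a(r,\beta)=\sum_{E\subsetneq I}\ \sum_{\ell k=r}a^E_\ell\frac{\mu(k)}{\varphi(k)}V_{I\setminus E}(\ell\beta). \]
We shall show that
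\begin{equation}\label{approx}
\sum_{r\le R}\ \sumstar_{c\bmod r}\int_{|\beta|\le1/(rY)}\Big|S_a\Big(\frac cr+\beta\Big)-T_a(r,\beta)\Big|^2\dif\beta=o(1).
\end{equation}

The terms with $E=I$ in \eqref{split} contribute $O(\|a\|^2R/Y)=o(1)$. Now let $E'=I\setminus E$ be non-empty. We sum over $c$ by orthogonality, use $\varphi(\ell k)\le\ell\varphi(k)$, replace $\ell\beta$ by $\beta$, and sum $|a^E_\ell|^2$ over $\ell$. The contribution of $E$ is then
\begin{equation}\label{imprim}
\ll\sum_{k\le R}\frac1{\varphi(k)}\sum_{\chi\bmod k}|\tau(\chi)|^2\int_{|\beta|\le1/(kY)}|S_{E'}(\chi,\beta)-\delta_\chi V_{E'}(\beta)|^2\dif\beta.
\end{equation}
Let $\chi$ be induced by the primitive character $\chi^*$ modulo $r$, and write $k=rd$. Then $|\tau(\chi)|^2/\varphi(k)\le r/\varphi(rd)\ll\cL/d$. Moreover,
\[ S_{E'}(\chi,\beta)=\sum_{F\subseteq E'}\ \sum_{\ell|d}\mu(\ell)a^F_\ell\chi^*(\ell)S_{E'\setminus F}(\chi^*,\ell\beta), \]
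again with $O(1)$ non-zero terms. The term $F=\emptyset$, together with $-\delta_\chi V_{E'}$, contributes $O(\cL^2\Delta_{E'})$ to \eqref{imprim}. In the other terms $\ell\ge z$. By \eqref{gauss}, the disjointness of the arcs and Parseval's identity,
\[ \sum_{r\le R}\ \sumstar_{\chi\bmod r}\int_{|\beta|\le1/(r\ell Y)}|S_{E'\setminus F}(\chi,\ell\beta)|^2\dif\beta\le\frac{\|a^{E'\setminus F}\|^2}\ell. \]
These terms therefore contribute $\ll\cL^2\sum_{\ell\ge z}|a^F_\ell|^2\ell^{-2}\ll\cL^2z^{-2}$. In view of \eqref{Deltabound}, this proves \eqref{approx}.

Define $T_b$ in the same way from $h$. Since $S_a$ and $S_b$ have bounded $L^2$-norms, \eqref{approx} shows that the integral in \eqref{major} equals $\mathcal T+o(1)$, where
\[ \mathcal T=\sum_{r\le R}\varphi(r)\int_{|\beta|\le1/(rY)}T_a(r,\beta)\overline{T_b(r,\beta)}\dif\beta. \]

\section{Evaluation of $\mathcal T$}

Trivially $T_a,T_b\ll Q$, so the range $|\beta|<Q^{-5}$ is negligible. Write $\beta=\pm Q^{-v}$. The substitution $x=|\beta|y$ gives, uniformly in $v\in\R$,
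\begin{equation}\label{Vasymp}
V_E(\beta)=\frac{|\beta|^{-1/2+it}}\cL\Big(\kappa_\pm G_E(v)+O\Big(\frac1\cL\Big)\Big),\qquad\kappa_\pm=\int_0^\infty x^{-1/2-it}e(\pm x)\dif x.
\end{equation}
To bound the error, we use $G_E(v+u_x)-G_E(v)\ll|\log x|/\cL$, and on $x\ge1$ we integrate by parts once. We have $|\kappa_\pm|^2=|\Gamma(1/2+it)|^2e^{\pm\pi t}/(2\pi)$, and hence
\begin{equation}\label{kappa}
|\kappa_+|^2+|\kappa_-|^2=1.
\end{equation}
From \eqref{Vasymp} we get
\[ T_a(r,\beta)=\frac{|\beta|^{-1/2+it}}\cL\sum_{E\subsetneq I}\ \sum_{\ell k=r}\frac{\mu(k)w_E(\ell)}{\ell\varphi(k)}\Big(\kappa_\pm G_{I\setminus E}(v-u_\ell)+O\Big(\frac1\cL\Big)\Big). \]
The factor $\mu(k)/(\ell\varphi(k))$ is always $O(1/\varphi(r))$. It equals
\[ (-1)^{|E|}\frac{\mu(r)}{\varphi(r)}\Big(1+O\Big(\frac1z\Big)\Big) \]
unless $p^2|r$ for some $p\ge z$. The sum of $1/\varphi(r)$ over these exceptional $r\le R$ is $O(\cL^2/z)$, and the sum over all $r\le R$ is $O(\cL)$. Using \eqref{kappa}, we obtain
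\begin{equation}\label{Tsum}
\mathcal T=\frac1\cL\int_0^2\sum_{r\le Q^v/Y}\frac{\mu^2(r)}{\varphi(r)}X_a(r,v)\overline{X_b(r,v)}\dif v+O\Big(\frac1\cL\Big).
\end{equation}
Here
\[ X_a(r,v)=\sum_{E\subsetneq I}(-1)^{|E|}\sum_{\ell|r}w_E(\ell)G_{I\setminus E}(v-u_\ell), \]
and $X_b$ is the analogous sum over $E'\subsetneq J$ and $\ell'|r$. We have dropped the condition $r\le R$, which is automatic because $X_a(r,v)=0$ for $v>\sigma$.

We multiply out $X_a\overline{X_b}$ and sum over $r$ first. Let $\ell''$ be the least common multiple of $\ell$ and $\ell'$. It is square-free and has $O(1)$ prime factors, all at least $z$. Since $\sum_{r\le x}\mu^2(r)/\varphi(r)=(\log x)_++O(1)$, it follows that
\[ \frac1\cL\sum_{\substack{r\le Q^v/Y\\ \ell''|r}}\frac{\mu^2(r)}{\varphi(r)}=\frac{(v-1-u_{\ell''})_++o(1)}{\ell''} \]
uniformly. As $\sum_{\ell,\ell'}|w_E(\ell)w'_{E'}(\ell')|/\ell''\ll1$, the term $o(1)$ is harmless.

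The primes common to $\ell$ and $\ell'$ determine subsets $I_0\subseteq E$ and $J_0\subseteq E'$ and a bijection $\pi:I_0\to J_0$. Put
\[ I_1=I\setminus E,\quad I_2=E\setminus I_0,\quad J_1=J\setminus E',\quad J_2=E'\setminus J_0. \]
Write $\ell=\ell_0\ell_2$ and $\ell'=\ell_0\ell_2'$ with $\ell_0=(\ell,\ell')$, and substitute $x=v-u_{\ell''}$. The integral over $v$ becomes
\[ \int_1^\infty(x-1)G_{I_1}(x+u_{\ell_2'})\overline{H_{J_1}(x+u_{\ell_2})}\dif x. \]
It is to be summed with the weight $(-1)^{|I_2|+|J_2|}w_E(\ell)\overline{w'_{E'}(\ell')}/(\ell_0\ell_2\ell_2')$. The condition $(\ell_2,\ell_2')=1$ may be dropped at the cost of $O(1/z)$. By Mertens' theorem, the measure with mass $u_p/p$ at each $u_p$ tends weakly to Lebesgue measure. Hence the sum over $\ell_0$ and $\pi$ tends to $\Pi(I_0,J_0)$. The sums over $\ell_2'$ and $\ell_2$ tend to $C_{I_1,J_2}(x)$ and $C'_{J_1,I_2}(x)$, respectively. Comparing with \eqref{Xi}, we conclude that
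\[ \mathcal T=\Xi(g,h)+o(1). \]
This establishes \eqref{major}, subject to the bound \eqref{Deltabound}.

\section{A mean value estimate for products of sums over primes}

Let $\omega_1,\dots,\omega_k$ be functions as in Lemma \ref{qrh}, and let $P=P_1\cdots P_k$. We put
\[ F_i(\chi,\xi)=\sum_p\frac{\chi(p)\log p}{p^{i\xi}}\omega_i\Big(\frac p{P_i}\Big),\qquad\tilde F_i(\xi)=\int_0^\infty y^{-i\xi}\omega_i\Big(\frac y{P_i}\Big)\dif y, \]
and
\[ \mathcal D(\chi,\xi)=\prod_{i\le k}F_i(\chi,\xi)-\delta_\chi\prod_{i\le k}\tilde F_i(\xi). \]
For the mean square below, the large sieve gives nothing better than $P^2$. We save a power of $P$ by combining Lemma \ref{hb} with large value estimates, in the manner of \cite{HB} and \cite{CDFMS}.

\begin{theorem}\label{mean}
Let $k\ge1$ and $0<\delta<1/10$. Suppose that $P_i\ge P^\delta$ for all $i$, that $R,T\ge1$, and that $RT\le P^{9/20-\delta}$. Then there is an $\eta=\eta(k,\delta)>0$ such that
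\[ \sum_{r\le R}\ \sumstar_{\chi\bmod r}\int_{-T}^T|\mathcal D(\chi,\xi)|^2\dif\xi\ll P^{2-\eta}. \]
Under GRH, $9/20$ may be replaced by $1/2$.
\end{theorem}

\begin{proof}
Let $\varepsilon$ be small in terms of $k$ and $\delta$, and let $P$ be large. If $r=1$ and $|\xi|\le2P^\varepsilon$, then Lemma \ref{qrh} gives $\mathcal D\ll P^{1-\delta/13}\log P$. The contribution of these pairs $(\chi,\xi)$ is acceptable, and we exclude them from now on. For the other pairs, $\delta_\chi\tilde F_i(\xi)\ll P^{-A}$. So we may replace $\mathcal D$ by $F=F_1\cdots F_k$.

Under GRH, Lemma \ref{qrh} gives $F\ll P^{1/2+2\varepsilon}$, which suffices since $R^2T\le P^{1-2\delta}$. Unconditionally it gives $|F|\le P^{13/14}$. The pairs with $|F|\le P^{0.54}$ contribute $O(R^2TP^{1.08})=O(P^{1.98})$. For $0.54\le v\le13/14$, let $\mathcal X$ be the set of pairs with $P^v<|F|\le2P^v$. We measure it by counting measure in $\chi$ and Lebesgue measure in $\xi$. It is enough to show that
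\begin{equation}\label{aimX}
\operatorname{meas}\mathcal X\ll P^{2-2v-\delta/14+O(\varepsilon/\delta)}.
\end{equation}

At each point of $\mathcal X$ we have $|F_i|>P_i^v$ for some $i$. Adding the prime powers changes $F_i$ by $O(P_i^{1/2})$. We then apply Lemma \ref{hb} with $Z=P^{1/9}$, split all variables dyadically by means of $w$, and remove $\omega_i$ by Mellin inversion. This gives
\[ P_i^v\ll(\log P)^{20}\max\ \max_{|\xi'-\xi|\le P^\varepsilon}\ \prod_l|B_l(\chi,\xi')|. \]
The first maximum is over products of at most $20$ polynomials of the form
\[ B(\chi,\xi)=\sum_nc_n\chi(n)n^{-i\xi}w(n/N),\qquad c_n=1,\ \log n\ \text{ or }\ \mu(n)1_{n\le Z}, \]
whose lengths $N$ are powers of $2$ with product $\asymp P_i$. The factors with $N<P^\varepsilon$ have product $O(P^{20\varepsilon}\log P)$. Put $v'=v-21\varepsilon/\delta$, so that $v'\ge1/2$ and $P_i^{v-v'}\ge P^{21\varepsilon}$. It follows that some factor satisfies
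\begin{equation}\label{Blarge}
P^\varepsilon\le N\ll P\quad\text{and}\quad|B(\chi,\xi')|\ge N^{v'}\ \text{ for some }\xi'\text{ with }|\xi'-\xi|\le P^\varepsilon.
\end{equation}
There are only $O(\log P)$ polynomials $B$. We fix one of them and estimate the measure of the part $\mathcal X_B$ of $\mathcal X$ on which \eqref{Blarge} holds. Note that
\[ R^2(T+2P^\varepsilon)^2\ll P^{9/10-2\delta+2\varepsilon}. \]

First suppose that $N^4\le P^{1-\delta/2}$. Let $j$ be the largest integer with $X:=N^j\le P^{1-\delta/2}$. Then $4\le j\le1/\varepsilon$, and therefore
\[ P^{(4/5)(1-\delta/2)}\le X\le P^{1-\delta/2}. \]
We apply Lemma \ref{large} to $B^j$, with $G\ll XP^\varepsilon$ and $V=X^{v'}$, and to a maximal $1$-spaced set of pairs $(\chi,\xi')$ as in \eqref{Blarge}. We obtain
\[ \operatorname{meas}\mathcal X_B\ll P^{O(\varepsilon)}\big(X^{2-2v'}+P^{9/10-2\delta}X^{\varrho}\big),\qquad\varrho=\min(1-2v',4-6v'). \]
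Here $X^{2-2v'}\le P^{2-2v'-\delta/14}$. Since $-2\le\varrho\le0$, we also have $X^\varrho\le P^{4\varrho/5+\delta}$. Moreover,
\begin{equation}\label{critical}
\frac9{10}+\frac45\varrho\le2-2v'.
\end{equation}
For $v'\le3/4$ this follows from $\varrho\le1-2v'$, and for $v'\ge3/4$ it follows from $\varrho\le4-6v'$. Hence $\mathcal X_B$ satisfies \eqref{aimX}.

Now suppose that $N^4>P^{1-\delta/2}$. Then $N>2Z$, so $c_n$ is $1$ or $\log n$. We write $B$ as a Mellin integral of $L(s+i\xi',\chi)$ and move the contour to $\Re s=1/2$. For $r=1$ the residue is negligible, because $|\xi'|\ge P^\varepsilon$. Thus \eqref{Blarge} implies
\[ N^{v'}\ll N^{1/2}\log P\int_{|y-\xi|\le2P^\varepsilon}|L(1/2+iy,\chi)|\dif y. \]
We take eighth powers, apply H\"older's inequality and integrate over $\mathcal X_B$. Lemma \ref{eighth} gives
\[ \operatorname{meas}\mathcal X_B\ll P^{9/10-2\delta+O(\varepsilon)}N^{4(1-2v')}\ll P^{2-2v'-1/10+O(\varepsilon)}. \]
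This also satisfies \eqref{aimX}, and the theorem is proved.
\end{proof}

\section{Estimation of $\Delta_E$}

Let $k=|E|$. We insert the factors $w(p_i/P_i)$ into $S_E$, and the corresponding factors into the $k$-fold integral that gives $V_E$. The $P_i$ run over powers of $2$ with $P_i\ge z/2$ and $P=\prod P_i\ll Q^{\alpha(g)}$. In this way $S_E(\chi,\beta)-\delta_\chi V_E(\beta)$ becomes a sum of $O(\cL^k)$ expressions
\[ P^{-1/2}\int e(y\beta)\dif\lambda_\chi(y). \]
Here $\lambda_\chi$ is a complex measure on $[2^{-k}P,2^kP]$ with $\int y^{-i\xi}\dif\lambda_\chi(y)=\mathcal D(\chi,\xi)$, and $\mathcal D$ is formed with the weights
\[ \omega_i(x)=\cL^{-1}g_i(u_{P_ix})(P_ix)^{-it}x^{-1/2}w(x). \]
These satisfy the conditions of Lemma \ref{qrh}. It suffices to save a power of $Q$ in
\[ \Delta=\frac1P\sum_{R_1\le r<2R_1}\ \sumstar_{\chi\bmod r}\int_{|\beta|\le1/(R_1Y)}\Big|\int e(y\beta)\dif\lambda_\chi(y)\Big|^2\dif\beta \]
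for $1\le R_1\le R$.

If $R_1>PQ^\varepsilon/Y$, we apply Lemma \ref{ls} for each $\beta$. The continuous part of $\lambda_\chi$ occurs only for $r=1$, and we estimate it trivially. This gives
\[ \Delta\ll\frac{R_1^2+P}{R_1Y}\ll\frac RY+Q^{-\varepsilon}, \]
which is sufficient.

Now let $R_1\le PQ^\varepsilon/Y$. In particular $P\ge Q^{1/2}$. Put $T=PQ^{2\varepsilon}/(R_1Y)$, so that $T\ge Q^\varepsilon\max(1,P|\beta|)$ in the range of integration. We pass from $\beta$ to $\xi$ by a smooth variant of Gallagher's lemma \cite{Gal}. Choose $W\in C_0^\infty(0,\infty)$ equal to $1$ on $[2^{-k},2^k]$. The Mellin transform of $W(y/P)e(y\beta)$ at $i\xi$ is $\ll((1+P|\beta|)/|\xi|)^A$. By Mellin inversion,
\[ \int e(y\beta)\dif\lambda_\chi(y)=\int_0^\infty e(y\beta)W\Big(\frac yP\Big)\Theta_\chi(y)\frac{\mathrm dy}y+O(Q^{-A}), \]
where
\[ \Theta_\chi(y)=\frac1{2\pi}\int_{-T}^T\mathcal D(\chi,\xi)y^{i\xi}\dif\xi. \]
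By Plancherel's theorem for the Fourier and Mellin transforms, the square of the main term has integral over $\beta\in\R$ equal to
\[ \int_0^\infty\Big|W\Big(\frac yP\Big)\Theta_\chi(y)\Big|^2\frac{\mathrm dy}{y^2}\ll\frac1P\int_{-T}^T|\mathcal D(\chi,\xi)|^2\dif\xi. \]
Consequently,
\[ \Delta\ll\frac1{P^2}\sum_{r\le2R_1}\ \sumstar_{\chi\bmod r}\int_{-T}^T|\mathcal D(\chi,\xi)|^2\dif\xi+Q^{-1}. \]
We have
\[ 2R_1T\ll PQ^{-1+3\varepsilon}\ll P^{1-(1-3\varepsilon)/\alpha(g)}. \]
Recall that $\alpha(g)<\sigma_0$. The number $1-1/\sigma_0$ is $9/20$, or $1/2$ under GRH. Hence Theorem \ref{mean} applies once $\varepsilon$ and the parameter $\delta$ of that theorem are small enough. It gives $\Delta\ll P^{-\eta}\ll Q^{-\eta/2}$.

This proves \eqref{Deltabound}. With it, \eqref{major}, \eqref{aimM} and Theorems \ref{moments} and \ref{main} are established.

\section{Notes}

We have not removed GRH in the square $20/11\le u^+,u^-<2$, and Corollary \ref{cor1} accordingly stops short of the conditional support $4$ of \cite{CL}. The only obstacle is the range of Theorem \ref{mean}. If that theorem holds with some $\theta\le1/2$ in place of $9/20$, then our proof gives Theorem \ref{main} with $1/(1-\theta)$ in place of $20/11$. The value $9/20$ comes from equality in \eqref{critical} at $v'=3/4$. This occurs when Heath-Brown's identity produces five smooth factors of length about $P^{1/5}$.

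The condition $\max(u^+,u^-)<2$ is of a different nature, since it marks the end of the range of the large sieve. For a test function which is even in each variable separately, it forces $|u_1|+\dots+|u_n|<2$. Thus we dispense with the average over $t$ for the support region \eqref{region}, but not for the whole class of even test functions in \cite{CL}. For $n=1$ that would require the one-level density with support in $(-4,4)$, far beyond what is known \cite{DPR}.

\end{document}
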